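\documentclass{amsart}

\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\mco}{\mathcal O}
\newcommand{\mcd}{\mathcal D}
\newcommand{\mcf}{\mathcal F}
\newcommand{\mcl}{\mathcal L}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fH}{\mathfrak H}
\newcommand{\ee}{\mathbf e}
\newcommand{\hh}{\operatorname{H}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\mathrm{GL}}
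\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GSpin}{\mathrm{GSpin}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\pos}[1]{[\![{#1}]\!]}

\begin{document}

\title[Theta series in coherent cohomology]{Theta series in coherent cohomology\\ and the Jacquet--Langlands correspondence in weight one}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The weight one coherent cohomology of a Shimura curve is often entirely torsion, and then the classical Jacquet--Langlands correspondence says nothing about it. Iyengar, Khare and Manning transferred this torsion to modular curves by means of modularity lifting theorems, under hypotheses on the prime and on the residual Galois representation. We prove that the transfer exists without such hypotheses. At every prime of good reduction, the Hecke algebra of the weight one cohomology complex of a Shimura curve over $\QQ$ is a quotient of the weight one Hecke algebra of a modular curve of explicit level.

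The proof uses no Galois representations. We attach to the special divisors on an orthogonal Shimura variety of even dimension $n$ classes in the first cohomology of the Hodge bundle on the integral model. We show that their generating series, torsion included, is a Katz modular form of weight $n/2$. On the square of a Shimura curve these classes are the Hecke operators.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{se:intro}

Since Hecke and Eichler, theta series have been used to pass from a quaternion algebra to $\GL_2$. For a definite algebra the Brandt matrices $B(m)$ count lattice vectors, and so $\sum B(m)q^m$ is a modular form. This one identity transfers the whole Hecke algebra, along with all the congruences it records. In this paper we prove such an identity for indefinite algebras in weight one.

To see what is special about weight one, recall an example of Mestre~\cite[Appendix A]{Edixhoven}. There is a Katz eigenform of weight one and level $1429$ in characteristic $2$ whose Galois representation has image $\SL_2(\mathbb F_8)$. It cannot lift to characteristic zero, and so it gives torsion in $\hh^1(X_1(1429),\omega)$. On a Shimura curve whose level is maximal at a prime dividing the discriminant, \emph{all} the weight one cohomology is torsion, because complex weight one forms have no Steinberg components. A transfer of such classes has to be constructed over the integers.

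\subsubsection*{Weight one forms on Shimura curves}
Let $Y$ be a Shimura curve of level $N$ attached to an indefinite quaternion division algebra $D$ over $\QQ$ of discriminant $\fd$, and let $p\nmid \fd N$ be a prime. Let $\TT^D$ be the $\ZZ_p$-algebra generated by the Hecke operators $T_m$, including $T_p$, and the diamond operators, acting on $\RG(Y,\omega)$ in the derived category. Our main application, Theorem~\ref{th:JL}, is that
\[
\sum_{m\ge 1}T_m\,q^m
\quad\text{\emph{is a Katz modular form of weight one with coefficients in $\TT^D$.}}
\]
Its level is $\Gamma_1(\fd N)$ when $Y$ has level $K_1(N)$, and $\Gamma_1(\fd N^2)$ in general. It follows that $\TT^D$ is a quotient of the weight one Hecke algebra of the modular curve of that level. The prime $p$ may be $2$, and there is no localization at a maximal ideal.

\subsubsection*{Special divisors in coherent cohomology}
Let $S$ be the smooth integral model of an orthogonal Shimura variety of signature $(n,2)$, with $n\geq 2$ even, and let $\omega_S$ be its Hodge bundle. The special divisor attached to a vector $x$ has a canonical local equation $s_x$, a section of $\omega_S^{-1}$. So $1/s_x$ is a polar part of $\omega_S$. Summing over the vectors of norm $m$ in a coset $\mu$ gives a global polar part, and the obstruction to realizing it by a meromorphic form is a class
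\[
z(m,\mu)\in\hh^1(S,\omega_S)\,.
\]
Theorem~\ref{th:modularity} states that $\sum_m z(m,\mu)q^m$ is a Katz modular form of weight $n/2$ with coefficients in this module. The weight is one less than in the theorems of Hirzebruch--Zagier, Kudla--Millson and Borcherds on cycle classes. For surfaces it is one. When $S=Y\times Y$, Serre duality identifies $\hh^1(S,\omega_S)$ with the endomorphism ring of $\RG(Y,\omega)$, and the special classes with the Hecke operators.

Relations among the $z(m,\mu)$ come from Borcherds' singular additive lift of weight one. These relations must hold without denominators, since a denominator would destroy the torsion we are after. We prove this on a larger Shimura variety that has cusps, and then restrict. The prime $2$ requires an exact calculation of a constant term.

\subsubsection*{Relation to earlier work}
A torsion Jacquet--Langlands correspondence in weight one was first proved by Iyengar, Khare and Manning~\cite[Theorem 14.10]{IKM1}, who note that the question had been considered by Boxer, Calegari and Gee. They deduce it from $R=\TT$ theorems, proved by the patching method of Calegari and Geraghty~\cite{CG} and a numerical criterion. In \cite[Section 6]{IKM2} they sketch a more general version, joint with Diamond. That version assumes that $p$ is odd, that the residual representation $\overline\rho$ is absolutely irreducible on $G_{\QQ(\zeta_p)}$, and that at each prime dividing $\fd$ the level is maximal and $\overline\rho$ is non-scalar.

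Theorem~\ref{th:JL} gives the surjection of Hecke algebras with none of these assumptions. Where their hypotheses hold, those authors also determine its kernel. We do not determine the kernel in general, and we prove no $R=\TT$ theorem.

Our method is modelled on Borcherds' proof of the Gross--Kohnen--Zagier theorem~\cite{Bor99}, with his additive lift in place of his products. It relies on the integral theory of Howard and Madapusi Pera~\cite{HM}. Further sources are indicated in the subsections titled ``Notes''.

\subsubsection*{Leitfaden}
Section~\ref{se:katz} contains a modularity criterion with arbitrary coefficients. In Section~\ref{se:special} we construct the special classes and state the modularity theorem, which is proved in Section~\ref{se:lift}. Section~\ref{se:NT} applies it to Shimura curves.

\section{Katz modular forms}
\label{se:katz}

Fix a prime $p$, and a strict henselization $W$ of $\ZZ_{(p)}$ inside $\overline\QQ\subset\CC$. It is a discrete valuation ring with uniformizer $p$ that contains all roots of unity of order prime to $p$. Let $E$ be its field of fractions, and set $\ee(t)=e^{2\pi i t}$.

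\subsection*{A modularity criterion}
Let $M\ge 3$ be prime to $p$, and let $X(M)$ be the smooth, proper, geometrically connected modular curve of level $\Gamma(M)$ over $W$. A \emph{Katz form} of weight $k$ with coefficients in a $W$-module $A$ is an element of $\hh^0(X(M),\omega^k\otimes A)$. The group $\SL_2(\ZZ)$ acts on these forms on the right. We write $\sum a_m(f)q^m\in A\pos{q^{1/M}}$ for the expansion of $f$ at $\infty$.

We use the $q$-expansion principle~\cite[\S1.6]{Katz}: a form is determined by its expansion, and it has coefficients in a submodule of $A$ if its expansion does. Also, a form of level $\Gamma(M')$, with $M\mid M'$ and $p\nmid M'$, that is invariant under $\Gamma(M)$ descends to that level, because the covering is \'etale away from the cusps and tame at them. The same holds for $\Gamma_1(M)$ when $M\ge5$.

Let $M^!_k$ be the module of sections of $\omega^k$ over the complement of the cusps in $X(M)$. Fix a set $\Sigma$ of representatives for $\pm\Gamma(M)\backslash\SL_2(\ZZ)$, and set
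\[
\mathsf T=\begin{bmatrix}1&1\\0&1\end{bmatrix}\quad\text{and}\quad
\mathsf S=\begin{bmatrix}0&-1\\1&0\end{bmatrix}.
\]

\begin{lemma}
\label{le:criterion}
For $\gamma\in\Gamma(M)\backslash\SL_2(\ZZ)$, let $\Phi_\gamma\in A\pos{q^{1/M}}$ be series with $\Phi_{-\gamma}=(-1)^k\Phi_\gamma$ and $a_m(\Phi_{\gamma\mathsf T})=\ee(m)a_m(\Phi_\gamma)$. Suppose that
\[
\sum_{\gamma\in\Sigma}a_0\big((f|\gamma)\,\Phi_\gamma\big)=0\qquad\text{for all $f\in M^!_{2-k}$.}
\]
Then there is a Katz form $\Phi$ of weight $k$ with coefficients in $A$ such that $\Phi|\gamma$ has expansion $\Phi_\gamma$ for each $\gamma$.
\end{lemma}

\begin{proof}
The Kodaira--Spencer map identifies $\Omega^1\otimes\omega^{-k}$ with $\omega^{2-k}(-\text{cusps})$. The open curve is affine, so $\hh^1(X(M),\Omega^1\otimes\omega^{-k})$ is the cokernel of the map
\[
M^!_{2-k}\longrightarrow\bigoplus_{\text{cusps}}W[q^{-1/M}]
\]
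that records the terms of exponent $\le0$ in $f|\gamma$, for one $\gamma$ at each cusp. Map the right-hand module to $A$ by $(h_\gamma)\mapsto M\sum a_0(h_\gamma\Phi_\gamma)$. In the hypothesis each summand depends only on the cusp, and each cusp occurs $M$ times. So this map factors through $\hh^1$.

Grothendieck--Serre duality gives
\[
\Hom_W\big(\hh^1(X(M),\Omega^1\otimes\omega^{-k}),A\big)\cong\hh^0(X(M),\omega^k\otimes A)\,,
\]
with the pairing computed by residues. This yields $\Phi$. Evaluating on monomials shows that it has the stated expansions.
\end{proof}

\subsection*{The Weil representation}
Let $(L,Q)$ be an even lattice of even rank and signature $(b^+,b^-)$, with bilinear form $(x,y)=Q(x+y)-Q(x)-Q(y)$ and dual lattice $L'$. \emph{We always assume that $|L'/L|$ is prime to $p$.} The \emph{level} of $L$ is the least positive integer $M$ with $MQ(L')\subseteq\ZZ$. It is prime to $p$.

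Let $\mcf(L)$ be the module of functions $L'/L\to W$, and $1_\mu$ the characteristic function of a coset $\mu$. There is a right action of $\SL_2(\ZZ)$ on $\mcf(L)$ given by
\[
(\varphi|\mathsf T)(x)=\ee(Q(x))\varphi(x)\,,\qquad
(\varphi|\mathsf S)(x)=\frac{\ee((b^--b^+)/8)}{\sqrt{|L'/L|}}\sum_{y\in L'/L}\ee(-(x,y))\varphi(y)\,.
\]
The constant is a unit in $W$, by Milgram's formula. This action is the transpose of the representation $\rho_L$ of \cite{Bor98}. It is trivial on $\Gamma(M)$, commutes with isometries, and is compatible with orthogonal sums. With $\check\varphi(x)=\varphi(-x)$ one has
\begin{equation}
\label{eq:minus-one}
\varphi|(-1)=(-1)^{(b^+-b^-)/2}\check\varphi\,.
\end{equation}
If $b^+=b^-$, the order of $L'/L$ is a square, and $Q(\mu)\in\ZZ$, then
\begin{equation}
\label{eq:gamma0}
1_\mu|\gamma=1_{a\mu}\qquad\text{for }\gamma=\begin{bmatrix}a&b\\c&d\end{bmatrix}\in\Gamma_0(M)\,;
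\end{equation}
see \cite[\S4]{Scheithauer}. If $L$ is positive definite, then $\theta(\varphi)=\sum_{x\in L'}\varphi(x)q^{Q(x)}$ is a Katz form over $W$ of weight $b^+/2$, and $\theta(\varphi)|\gamma=\theta(\varphi|\gamma)$.

We will have to divide by theta series, in characteristic $p$ as well as in characteristic zero. The next result makes this possible.

\begin{lemma}
\label{le:theta}
Let $\Lambda$ be the root lattice $A_2^{\oplus5}$ if $p\ne3$, and $D_4^{\oplus5}$ if $p=3$. If $M$ is a multiple of the level of $\Lambda$, the forms $\theta(\phi)$, for $\phi\in\mcf(\Lambda)$, have no common zero on the scheme $X(M)$.
\end{lemma}

\begin{proof}
The theta series of a nonzero coset of $A_2$, respectively $D_4$, is
\[
3\,\eta(3\tau)^3/\eta(\tau)\,,\qquad\text{respectively}\qquad 8\,\eta(2\tau)^8/\eta(\tau)^4\,;
\]
the first identity is in \cite{BBG} and the second is Jacobi's. Up to a unit in $W$, the $24$th power of this series is a monomial in the discriminants of two elliptic curves related by an isogeny of degree prime to $p$. So it has no zero away from the cusps. Its fifth power is one of the $\theta(\phi)$.

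The level of $\Lambda$ is a prime $\ell$, and $\Gamma_0(\ell)$ acts on $1_0$ by a sign. The other cosets of $\Gamma_0(\ell)$ are represented by the matrices $\mathsf S\mathsf T^j$. Hence $(1_0|\gamma)(0)$ is a unit for each $\gamma$, and $\theta(1_0)$ has no zero along the cusps.
\end{proof}

\section{Special divisors in coherent cohomology}
\label{se:special}

In this section $L$ has signature $(n,2)$ with $n=2k\ge2$. Set $V=L\otimes\QQ$ and $G=\GSpin(V)$. Let $\mcd$ be one of the two components of
\[
\{[w]\in\mathbb P(V_\CC)\mid Q(w)=0\text{ and }(w,\overline w)<0\}\,.
\]
A vector $x\in V$ defines a section $s_x=(x,-)$ of the dual of the tautological line bundle on $\mcd$. If $x\neq0$, then $s_x$ has a zero only when $Q(x)>0$.

\subsection*{Integral models}
Let $K_L$ be the intersection of $G(\A_f)$ with the unit group of the Clifford algebra of $L\otimes\widehat\ZZ$. It acts trivially on $L'/L$. Let $K=K_pK^p\subset G(\A_f)$ be a compact open subgroup that preserves $L\otimes\widehat\ZZ$, with $K_p=(K_L)_p$. Let $\Gamma$ be the stabilizer of $\mcd$ in $G(\QQ)\cap K$.

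We write $S$ for the connected component, with complex points $\Gamma\backslash\mcd$, of the integral canonical model over $W$ of the Shimura variety of level $K$; see \cite{Kisin,MP16,KMP}. It is a smooth Deligne--Mumford stack, and shrinking $K^p$ gives finite \'etale covers. It carries a line bundle $\omega_S$ that extends the tautological bundle.

We use the following facts. For (S1) and (S4) see \cite[\S4.1]{MP19} and \cite[Sections 4 and 8]{HM}. For (S2) and (S3) see \cite[Section 5]{MP16} and \cite[Section 6]{HM}.

\begin{enumerate}[\quad\rm(S1)]
\item
The special fiber of $S$ is irreducible.

\item
Let $K\subseteq K_L$. For $m>0$ and $\mu\in L'/L$, the moduli stack of special endomorphisms of norm $m$ and coset $\mu$ is a finite unramified $S$-stack $Z(m,\mu)$. \'Etale locally on $S$ it is a disjoint union of effective Cartier divisors, which we call its \emph{branches}. Over $\CC$ these are the divisors $s_x=0$, for $x\in\mu+L$ with $Q(x)=m$.

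For $\ell\ne p$, the local system attached to $V\otimes\QQ_\ell$ has a tautological section over $Z(m,\mu)$, which lies in the coset $\mu+L\otimes\ZZ_\ell$. If a branch has ideal $I$, the obstruction to deforming the special endomorphism to its first order neighborhood is a generator of $(I/I^2)\otimes\omega_S^{-1}$. Over $\CC$ this generator is the class of $s_x$.

\item
Let $L^\sharp=L\oplus\Lambda$, with $\Lambda$ positive definite, and let $K^\sharp\supseteq K$ be a level for $L^\sharp$. The inclusion of domains extends to a morphism $\iota\colon S\to S^\sharp$, and the identification of tautological bundles extends to $\iota^*\omega_{S^\sharp}\cong\omega_S$.

\item
Let $n\ge4$ and $L=U\oplus L_1$, where $U$ is the hyperbolic plane, with isotropic basis $e,e'$ and $(e,e')=1$. The map
\[
Z\mapsto w(Z)=Z+e'-Q(Z)e
\]
identifies $\mcd$ with a tube domain $L_1\otimes\RR+i\mathcal C$, where $\mathcal C$ is a component of the cone $Q<0$. Set $q^\lambda=\ee((\lambda,Z))$.

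Let $K$ be neat and $\mathcal W\subseteq\mathcal C$ a nonempty open subcone. Then some smooth toroidal compactification of $S$ has a boundary $W$-point along which the completed structure sheaf is $W\pos{q^{\lambda_1},\dots,q^{\lambda_n}}$. Here the $\lambda_i$ are a basis of a lattice containing $L_1'$, and their dual basis lies in $\mathcal W$. Along this point $2\pi i\,w(Z)$ generates the canonical extension of $\omega_S$.
\end{enumerate}

Call an effective Cartier divisor \emph{horizontal} if it is flat over $W$, that is to say, if it contains no component of the special fiber.

\begin{lemma}
\label{le:horizontal}
In the setting of {\rm(S3)}, with $\Lambda=0$ allowed, suppose $K\subseteq K_L$ and $K^\sharp\subseteq K_{L^\sharp}$. Let $\mu\in L'/L$ be nonzero and $\nu\in\Lambda'/\Lambda$. Then each branch of $Z(m,\mu+\nu)$ pulls back along $\iota$ to a horizontal divisor.
\end{lemma}

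\begin{proof}
Suppose not. Then the generic point of the special fiber of $S$ lifts to $Z(m,\mu+\nu)$ after a finite field extension. Choose a prime $\ell$ at which $\mu$ is nonzero, and project the tautological section to $V\otimes\QQ_\ell$. This gives a nonzero vector fixed by an open subgroup of the fundamental group of the special fiber.

By (S1), applied at all levels $K^p$, this fundamental group has the same image in $\SO(V\otimes\QQ_\ell)$ as that of $S_\CC$. Thus a subgroup of finite index in $\Gamma$ fixes the vector. Such a subgroup is Zariski dense in $\SO(V)$, which fixes no nonzero vector.
\end{proof}

\subsection*{Polar parts}
Let $\mcl$ be a line bundle on a smooth $W$-stack. A \emph{polar part} of $\mcl$ is a global section of $\mcl(Z)/\mcl$ for some horizontal divisor $Z$, where we allow $Z$ to be enlarged. The connecting homomorphism assigns to a polar part $P$ a class
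\[
\cl(P)\in\hh^1(\mcl)\,,
\]
which is zero if $P$ lifts to a section of $\mcl(Z)$. The sheaf $\mcl(Z)/\mcl$ is flat over $W$. Hence \emph{a polar part is determined by its complex fiber}, even when its class is torsion. We use this repeatedly.

\begin{proposition}
\label{pr:polar}
For $m>0$ and $\varphi\in\mcf(L)^K$, there is a unique polar part $P(m,\varphi)$ of $\omega_S$ whose pullback to $\mcd$ is
\[
\sum_{x\in L',\ Q(x)=m}\frac{\varphi(x)}{s_x}\,.
\]
Near a given point only the finitely many $s_x$ that vanish there contribute to this sum.
\end{proposition}

\begin{proof}
By uniqueness and \'etale descent we may assume $K\subseteq K_L$, and then by linearity that $\varphi=1_\mu$. If $\mu=0$, the terms $x$ and $-x$ cancel. If $\mu\ne0$, each branch $Z$ of $Z(m,\mu)$ is horizontal, by Lemma~\ref{le:horizontal}. The inverse of the generator in (S2) is a generator of $\omega_S(Z)/\omega_S$. Sum these generators over the branches.
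\end{proof}

The \emph{special classes} and their generating series are
\[
z(m,\varphi)=\cl P(m,\varphi)\in\hh^1(S,\omega_S)\qquad\text{and}\qquad
\Phi(\varphi)=\sum_{m>0}z(m,\varphi)q^m\,.
\]
One has $\Phi(\check\varphi)=-\Phi(\varphi)$ and $\Phi(1_0)=0$. So the condition $\varphi(0)=0$ in the theorem below excludes no series.

\begin{theorem}
\label{th:modularity}
Let $M\ge3$ be a multiple of the level of $L$ that is prime to $p$, and let $\varphi\in\mcf(L)^K$ satisfy $\varphi(0)=0$.
\begin{enumerate}[\quad\rm(1)]
\item
The series $\Phi(\varphi)$ is the expansion of a Katz form of weight $n/2$ and level $\Gamma(M)$ with coefficients in $\hh^1(S,\omega_S)$.
\item
If $\gamma\in\SL_2(\ZZ)$ and $(\varphi|\gamma)(0)=0$, then $\Phi(\varphi)|\gamma=\Phi(\varphi|\gamma)$.
\item
The form $2\Phi(\varphi)$ is cuspidal.
\end{enumerate}
\end{theorem}

The proof is given at the end of the next section.

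\subsubsection*{Notes}
The sections $s_x$ and their algebraic counterparts are used in \cite{HM} to compute improper intersections. The modularity theorem of that paper concerns divisor classes, has weight $1+n/2$, and is stated after applying a linear map to $\CC$. Over $\CC$, Theorem~\ref{th:modularity} follows from \cite[Theorem 14.3]{Bor98} by the duality argument of \cite{Bor99}. What is new is that it holds over $W$.

\section{Integrality of the additive lift}
\label{se:lift}

Until the last subsection we assume that $n\ge4$ and
\begin{equation}
\label{eq:split}
L=U\oplus L_1\qquad\text{with}\qquad L_1=U_1\oplus L_0\,,
\end{equation}
where $U$ and $U_1$ are hyperbolic planes and $L_0$ is positive definite. Then $\mcf(L)=\mcf(L_0)$ as representations of $\SL_2(\ZZ)$. Let $M$ be as in Theorem~\ref{th:modularity}.

\subsection*{The additive lift}
Let $F\in M^!_{2-k}\otimes\mcf(L)$ be invariant under the diagonal action of $\SL_2(\ZZ)$. For $x\in L'$, let $c(x)\in W$ be the coefficient of $q^{-Q(x)}$ in the value of $F$ at $x$. By \eqref{eq:minus-one} one has $c(-x)=-c(x)$.

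The hyperplanes $\lambda^\perp$, for $\lambda\in L_1'$ with $c(\lambda)\ne0$, are locally finite in $\mathcal C$. Fix a component $\mathcal W$ of their complement, and a point $y\in\mathcal W$ orthogonal to no nonzero vector of $L'_1$. Set
\[
\Pi=\{\lambda\in L_1'\mid(\lambda,y)>0\}\,.
\]
The following is the weight one case of Borcherds' theorem~\cite[Theorem 14.3]{Bor98}, with the singularities given by \cite[Theorem 6.2]{Bor98}.

\begin{theorem}[Borcherds]
\label{th:borcherds}
There is a meromorphic section $\Psi$ of the tautological bundle on $\mcd$ with the following properties.
\begin{enumerate}[\quad\rm(1)]
\item
It is invariant under each element of $\SO(L)$ that preserves $\mcd$ and $F$.
\item
Its polar part is $\frac12\sum_{x\in L',\,Q(x)>0}c(x)/s_x$.
\item
There is a constant $c_0\in\CC$ such that, for $\operatorname{Im}Z\in\mathcal W$ with $-Q(\operatorname{Im}Z)$ large, one has $\Psi=-2\pi i\,h(Z)\,w(Z)$, where
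\[
h(Z)=c_0+\sum_{\lambda\in\Pi}c(\lambda)\frac{q^\lambda}{1-q^\lambda}\,.
\]
\end{enumerate}
\end{theorem}

The normalizations in (2) and (3) agree, because $-2\pi i\,q^\lambda/(1-q^\lambda)$ has polar part $1/(\lambda,Z)$ along $(\lambda,Z)=0$.

\subsection*{The constant term}
Fix $u=\sum_if_i\otimes\varphi_i$ in $M^!_{2-k}\otimes\mcf(L)^K$. We apply the theorem above to
\[
F=\sum_{\gamma\in\Gamma(M)\backslash\SL_2(\ZZ)}u|\gamma\,.
\]
For $x\in L'$ set
\[
b(x)=\sum_{\gamma\in\Sigma}\sum_ia_{-Q(x)}(f_i|\gamma)\cdot(\varphi_i|\gamma)(x)\ \in W\,.
\]
Pairing $\gamma$ with $-\gamma$ and using \eqref{eq:minus-one} gives $c(x)=b(x)-b(-x)$. Hence the polar part of $\Psi$ is $\sum b(x)/s_x$. This is the complex fiber of
\begin{equation}
\label{eq:Pu}
P(u)=\sum_{\gamma\in\Sigma}\sum_i\sum_{m>0}a_{-m}(f_i|\gamma)\,P(m,\varphi_i|\gamma)\,.
\end{equation}

\begin{lemma}
\label{le:constant}
The number $2c_0$ lies in $W$, and $2c_0\equiv b(0)\bmod 2W$.
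\end{lemma}

\begin{proof}
Let $g$ act as $-1$ on $U\oplus U_1$ and as $1$ on $L_0$. Let $\sigma$ be the restriction of $-g$ to $L_1$. Then $\sigma$ preserves $\mathcal C$, and $g\,w(Z)=-w(\sigma Z)$. As $g$ acts trivially on $L'/L$, it fixes $\Psi$. Therefore
\[
h(\sigma Z)=-h(Z)\qquad\text{and}\qquad c(\sigma\lambda)=-c(\lambda)\,.
\]

Only finitely many of the hyperplanes meet the segment from $y$ to $\sigma y$. So the series for $h$ converges, away from its poles, when $\operatorname{Im}Z$ is near a large multiple of this segment, and it represents $h$ there by analytic continuation. Set $B=\Pi\setminus\sigma\Pi$. Then $\sigma\Pi\setminus\Pi=-B$, and $c$ has finite support on $B$. Adding the series for $h(Z)$ and $h(\sigma Z)$ gives
\[
0=2c_0+\sum_{\lambda\in B}c(\lambda)\Big(\frac{q^\lambda}{1-q^\lambda}+\frac{q^{-\lambda}}{1-q^{-\lambda}}\Big)
=2c_0-\sum_{\lambda\in B}c(\lambda)\,.
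\]
Thus $2c_0\in W$. For odd $p$ there is nothing more to prove.

Let $p=2$. The involution $-\sigma$ preserves $B$ and $c$, and its fixed points in $B$ are the elements of $\Pi\cap L_0'$. So modulo $2$ one has
\[
2c_0\equiv\sum_{\lambda\in\Pi\cap L'_0}\big(b(\lambda)-b(-\lambda)\big)
\equiv b(0)+\sum_{\lambda\in L_0'}b(\lambda)\,.
\]
Let $\theta$ denote theta series for $L_0$, and set $f=\sum_if_i\,\theta(\varphi_i)$. This form has weight $(2-k)+(k-1)=1$, and
\[
\sum_{\lambda\in L_0'}b(\lambda)=\sum_{\gamma\in\Sigma}a_0(f|\gamma)\,.
\]
In characteristic $2$ the Hasse invariant has weight one and expansion $1$ at each cusp. Its product with $f$ is thus a differential on the special fiber of $X(M)$ with poles only at the cusps. The sum above is the sum of its residues, which is zero.
\end{proof}

\begin{lemma}
\label{le:relation}
If $b(0)\in2W$, then $\cl P(u)=0$ in $\hh^1(S,\omega_S)$.
\end{lemma}

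\begin{proof}
The section $\Psi$ is invariant under $\Gamma$. It is algebraic on $S_\CC$: its product with a modular form that vanishes on its polar divisor is holomorphic, and the Koecher principle applies. We claim that $\Psi$ is defined over $E$ and has no pole along the special fiber. To check this we may assume that $K$ is neat.

Take the compactification and the boundary point given by (S4) for $\mathcal W$. If $\lambda\in\Pi$ and $c(\lambda)\neq0$, then $\lambda$ is positive on $\mathcal W$, so $q^\lambda$ is a nonconstant monomial in the $q^{\lambda_i}$. Also $c_0\in W$, by Lemma~\ref{le:constant}. Thus the rational section $\Psi$ is regular at the complex boundary point, and its Taylor series $-h$ lies in $W\pos{q^{\lambda_1},\dots,q^{\lambda_n}}$.

It follows that $\Psi$ is fixed by $\operatorname{Aut}(\CC/E)$, and so is defined over $E$. The power series ring is faithfully flat over the local ring at the closed point of the boundary section, so $\Psi$ is regular at that point. The special fiber of the compactification is irreducible, by (S1), and the claim follows.

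Hence $\Psi$ is a section of $\omega_S(Z)$ for a horizontal divisor $Z$. Its polar part agrees with $P(u)$ over $\CC$, and so equals $P(u)$.
\end{proof}

\begin{proposition}
\label{pr:split}
For $L$ as in \eqref{eq:split}, there is a class $\xi\in\hh^1(S,\omega_S)$ with $2\xi=0$ that has the following property. For each $\varphi\in\mcf(L)^K$, the series
\[
\Phi^*(\varphi)=\varphi(0)\,\xi+\Phi(\varphi)
\]
is a Katz form of weight $k$ and level $\Gamma(M)$, and $\Phi^*(\varphi)|\gamma=\Phi^*(\varphi|\gamma)$ for all $\gamma\in\SL_2(\ZZ)$.
\end{proposition}

\begin{proof}
The maps $u\mapsto\cl P(u)$ and $u\mapsto b(0)\in W/2W$ are $W$-linear. By Lemma~\ref{le:relation}, the first vanishes on the kernel of the second. The ring $W/2W$ is zero or a field, so there is a class $\xi$ with $2\xi=0$ and
\[
b(0)\,\xi+\cl P(u)=0\qquad\text{for all $u$.}
\]
For $u=f\otimes\varphi$ this reads, by \eqref{eq:Pu},
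\[
\sum_{\gamma\in\Sigma}a_0\big((f|\gamma)\,\Phi^*(\varphi|\gamma)\big)=0\,.
\]
The series $\Phi_\gamma=\Phi^*(\varphi|\gamma)$ transform under $\mathsf T$ as Lemma~\ref{le:criterion} requires. They do so under $-1$ by \eqref{eq:minus-one}, as $2\xi=0$. That lemma gives the result.
\end{proof}

\subsection*{Proof of Theorem~\ref{th:modularity}}
We return to a general lattice $L$. Let $\Lambda$ be as in Lemma~\ref{le:theta}, and set $L^\sharp=L\oplus\Lambda$. The rank of $L^\sharp$ exceeds the minimal number of generators of its discriminant group by at least $5$. An indefinite even lattice for which this excess is at least $3$ splits off a hyperbolic plane~\cite[Corollary 1.13.5]{Nikulin}. Applying this twice shows that $L^\sharp$ has the form \eqref{eq:split}.

The group $K$ normalizes $K_{L^\sharp}$. Set $K^\sharp=K\cdot K_{L^\sharp}$, and let $\iota\colon S\to S^\sharp$ be the morphism in (S3). For $\phi\in\mcf(\Lambda)$, the function $\varphi\otimes\phi$ is fixed by $K^\sharp$. Since $\varphi(0)=0$, it is supported on cosets $\mu+\nu$ with $\mu\ne0$. By Lemma~\ref{le:horizontal}, applied on finite \'etale covers, the polar divisor of $P(m,\varphi\otimes\phi)$ pulls back to a horizontal divisor on $S$. So this polar part can be pulled back, compatibly with $\cl$. One has
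\[
\iota^*P(m,\varphi\otimes\phi)=\sum_{\lambda\in\Lambda',\ Q(\lambda)<m}\phi(\lambda)\,P(m-Q(\lambda),\varphi)\,.
\]
Indeed, it suffices to check this on $\mcd$. There $s_{x+\lambda}$ restricts to $s_x$, which has no zeros if $x\ne0$ and $Q(x)\le0$.

Fix $M'$ prime to $p$ and divisible by $M$ and by the level of $\Lambda$. By Proposition~\ref{pr:split} and the formula above,
\[
H(\varphi,\phi)=\iota^*\Phi^*(\varphi\otimes\phi)
\]
is a Katz form on $X(M')$, with coefficients in $\hh^1(S,\omega_S)$ and expansion $\theta(\phi)\Phi(\varphi)$. The $q$-expansion principle gives
\[
\theta(\phi')H(\varphi,\phi)=\theta(\phi)H(\varphi,\phi')\qquad\text{for all $\phi,\phi'$.}
\]
The open sets on which the $\theta(\phi)$ are invertible cover $X(M')$, by Lemma~\ref{le:theta}. So the sections $H(\varphi,\phi)/\theta(\phi)$ glue to a Katz form of weight $k$. Taking $\phi=1_0$ shows that its expansion is $\Phi(\varphi)$.

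If $(\varphi|\gamma)(0)=0$, then $H(\varphi,\phi)|\gamma=H(\varphi|\gamma,\phi|\gamma)$, and (2) follows. In particular $\Phi(\varphi)$ is invariant under $\Gamma(M)$, so it descends to that level. This proves (1).

Finally, $2\Phi(\varphi)=\Phi(\varphi-\check\varphi)$. Each translate of $\varphi-\check\varphi$ under $\SL_2(\ZZ)$ is an odd function, and so vanishes at $0$. By (2), no expansion of $2\Phi(\varphi)$ has a constant term, which is (3). \qed

\subsubsection*{Notes}
Enlarging the lattice in order to acquire cusps is Borcherds' embedding trick~\cite[Section 8]{Bor98}. H\"ormann~\cite{Hormann} and Howard and Madapusi Pera~\cite{HM} use $q$-expansions to study the divisors of Borcherds products on integral models. Cancelling a theta series from a generating series is an idea from the work of Yuan, Zhang and Zhang~\cite{YZZ}. Additive lifts of weight one for lattices of the form \eqref{eq:split} are studied over $\CC$ by Wang and Williams~\cite{WW}.

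\section{Number theoretic applications}
\label{se:NT}

Let $D$ be an indefinite quaternion division algebra over $\QQ$, with discriminant $\fd$, reduced norm $\operatorname{Nm}$ and maximal order $\mco_D$. Let $N\ge4$ and $p\nmid\fd N$. Fix isomorphisms $D\otimes\RR\cong M_2(\RR)$ and $\mco_D\otimes W\cong M_2(W)$.

\subsection*{Shimura curves}
In this section $K$ denotes an open subgroup of $\widehat\mco_D^\times$ that contains the principal congruence subgroup $K(N)$. We assume that $K$ is small enough for the moduli problem of false elliptic curves of level $K$ to be representable. We attach to $K$ a monoid $\Delta\subset\widehat\mco_D$ with unit group $K$, and an integer $M$, in one of two ways.
\begin{enumerate}[\quad\rm(a)]
\item
The integer $N$ is prime to $\fd$, and $\Delta$ consists of the elements congruent to $\left[\begin{smallmatrix}1&*\\0&*\end{smallmatrix}\right]$ modulo $N$, under a fixed isomorphism $\mco_D/N\cong M_2(\ZZ/N)$. Thus $K=K_1(N)$. Set $M=\fd N$.
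\item
The group $K$ is arbitrary, and $\Delta$ consists of the elements congruent modulo $N$ to an element of $K$. Set $M=\fd N^2$.
\end{enumerate}

The Shimura curve $Y$ of level $K$ is smooth and proper over $W$; see \cite{Buzzard}. The line bundle $\omega$ on $Y$ is the summand of the invariant differentials of the universal abelian surface cut out by a rank one idempotent in $M_2(W)$. One has
\[
Y(\CC)=D_+^\times\backslash(\fH\times\widehat D^\times)/K\,,
\]
and the complex sections of $\omega$ are the functions with
\[
f(xz,xg\kappa)=j(x,z)f(z,g)\qquad\text{for $x\in D_+^\times$ and $\kappa\in K$.}
\]
Here $j(x,z)=cz+d$ for $x=\left[\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right]$. Right translation by adeles away from $p$ preserves the integral models and $\omega$.

Let $\Delta_m$ be the set of $\delta\in\Delta$ with $\operatorname{Nm}(\delta)\widehat\ZZ=m\widehat\ZZ$. The complex Hecke and diamond operators are
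\[
(T_mf)(z,g)=\sum_{\delta\in K\backslash\Delta_m}f(z,g\delta^{-1})\qquad\text{and}\qquad
(\langle d\rangle f)(z,g)=f(z,g\tilde d)\,,
\]
where $\tilde d\in\widehat\ZZ^\times$ is congruent to $d$ modulo $N$. In case (b) one has $T_m=0$ unless $m$ is prime to $N$. These operators commute, and the usual double coset identities give
\begin{equation}
\label{eq:euler}
\sum_{m\ge1}T_m\,m^{-s}=\prod_{\ell\mid M}(1-T_\ell\ell^{-s})^{-1}\prod_{\ell\nmid M}(1-T_\ell\ell^{-s}+\langle\ell\rangle\ell^{-2s})^{-1}\,.
\end{equation}

Choose representatives $g_i\in\widehat\mco_D^\times$, trivial at $p$, for the connected components $Y_i$ of $Y$, and write $Y_i(\CC)=\Gamma_i\backslash\fH$. In case (a) there is one component, and we take $g_1=1$. Set
\[
\Delta_m^{ij}=\{x\in D\cap g_i\Delta g_j^{-1}\mid\operatorname{Nm}(x)=m\}\,.
\]
Then
\begin{equation}
\label{eq:hecke}
(T_mf)(z,g_j)=\sum_i\ \sum_{x\in\Gamma_i\backslash\Delta_m^{ij}}j(x,z)^{-1}f(xz,g_i)\,.
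\end{equation}

\subsection*{Hecke operators as special classes}
Set $C=\RG(Y,\omega)$, and consider the line bundle $\mcl=(\Omega^1_{Y/W}\otimes\omega^{-1})\boxtimes\omega$ on $Y\times Y$. Serre duality and the K\"unneth formula give
\begin{equation}
\label{eq:End}
\hh^1(Y\times Y,\mcl)\cong\End_{\mathsf D(W)}(C)\,.
\end{equation}

By a \emph{correspondence} we mean a scheme $Z$ with finite flat maps $p_1,p_2\colon Z\to Y$, together with an $\mco_Y$-linear map $p_{2*}p_1^*\omega\to\omega$. Correspondences act on $C$, and they compose by fiber product.

Suppose $Z$ is a divisor in $Y\times Y$ that is finite over both factors. Taking residues in the first variable identifies the sections of $\mcl(Z)/\mcl$ with the maps $p_{2*}p_1^*\omega\to\omega$. The trace in Serre duality is the sum of residues, so a polar part $P$ acts on $C$ as $\cl(P)$. We fix the sign in \eqref{eq:End} accordingly.

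A general correspondence can be pushed forward to such a divisor without changing its action, and so it too has a polar part. It follows that \emph{correspondences with the same action on complex meromorphic sections of $\omega$ have the same action on $C$}.

In case (a) let $L$ be the lattice of $x\in\mco_D$ whose first column is divisible by $N$. In case (b) set $L=N\mco_D$. With $Q=\operatorname{Nm}$, this lattice has signature $(2,2)$ and level $M$, and $|L'/L|$ is a square. The set $D\cap g_i\Delta g_j^{-1}$ is a union of nonzero cosets of $L$ in $\mco_D\subseteq L'$. Let $\varphi_{ij}\in\mcf(L)$ be its characteristic function.

The group $G=\GSpin(D)$ consists of the pairs $(h_1,h_2)\in D^\times\times D^\times$ with equal norms, acting by $x\mapsto h_1xh_2^{-1}$. Let $S$ be the component defined in Section~\ref{se:special} for the level
\[
G(\A_f)\cap(g_iKg_i^{-1}\times g_jKg_j^{-1})\,,
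\]
which preserves $L\otimes\widehat\ZZ$ and fixes $\varphi_{ij}$. Then $S=Y_i\times Y_j$, by the uniqueness of integral canonical models.

\begin{proposition}
\label{pr:hecke}
There are isomorphisms $\omega_S\cong\mcl|_{Y_i\times Y_j}$ over $W$ under which the polar parts $P(m,\varphi_{ij})$, for all $i,j$, form a correspondence with complex fiber $T_m$.
\end{proposition}

\begin{proof}
We identify $\fH\times\fH$ with $\mcd$ by means of
\[
w=\begin{bmatrix}z_1&-z_1z_2\\1&-z_2\end{bmatrix},\qquad\text{for which}\qquad
(x,w)=j(x,z_2)(z_1-xz_2)\,.
\]
The section $w$ has the automorphy factor of weight $(1,1)$. Let $\epsilon$ be the trivialization of $\omega$ on $\fH$ used to write sections as functions. Then $w\mapsto(dz_1\otimes\epsilon^{-1})\boxtimes\epsilon$ defines an isomorphism $\alpha\colon\omega_S\to\mcl$ over $S_\CC$. Under $\alpha$ the polar part $1/s_x$ acts by
\[
f\longmapsto\operatorname*{Res}_{z_1=xz_2}\frac{f(z_1)\,dz_1}{j(x,z_2)(z_1-xz_2)}=j(x,z_2)^{-1}f(xz_2)\,.
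\]
As $\Gamma_i$ acts freely on $\fH$, comparison with \eqref{eq:hecke} shows that the $P(m,\varphi_{ij})$ give $T_m$ over $\CC$.

Next we show that $\alpha$ is an isomorphism over $W$. The scheme $S$ is smooth and proper with geometrically connected fibers, so $\operatorname{Pic}(S)\to\operatorname{Pic}(S_\CC)$ is injective. Thus $\alpha=t\beta$, where $\beta$ is an isomorphism over $W$ and $t\in\CC^\times$. We must show that $t\in W^\times$.

This can be checked on a finite \'etale cover, so we may assume $K=K(N)$ and $L=N\mco_D$. Translating by $g_i$ and $g_j$, which normalize $K(N)$, we may also assume $g_i=g_j=1$. Then $Z(1,1+L)$ is horizontal, by Lemma~\ref{le:horizontal}, and its complex fiber is the diagonal. So it is the diagonal $Z$ of $S$, and $P(1,1_{1+L})$ generates $\omega_S(Z)/\omega_S$. The map $\alpha$ takes it to the polar part of the identity correspondence, which generates $\mcl(Z)/\mcl$. Hence $t$ is a unit in $\hh^0(Z,\mco_Z)=W$.

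It remains to see that the polar divisor is finite over both factors. It is the closure of its generic fiber, and isogenies specialize. So each of its points is a pair of false elliptic curves linked by an $\mco_D$-linear isogeny of bounded degree. Over an algebraically closed field, a false elliptic curve has only finitely many $\mco_D$-stable subgroup schemes of given order. At $p$ this holds because its $p$-divisible group is the square of one of height two and dimension one. This gives the finiteness.
\end{proof}

We write $T_m$ also for the resulting endomorphism of $C$. Any correspondence over $W$ with the same complex fiber gives the same endomorphism. In particular $T_m$ is the usual operator when $p\nmid m$, and $T_p$ is the usual trace divided by $p$. For the same reason the $T_m$ and the $\langle d\rangle$ commute and satisfy \eqref{eq:euler} in $\End_{\mathsf D(W)}(C)$. Let $\TT^D$ be the $W$-algebra that they generate.

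\subsection*{The Jacquet--Langlands transfer}
Let $\TT(M)$ be the $W$-algebra generated by all the Hecke and diamond operators on $\hh^0(X_1(M),\omega\otimes E/W)$; see \cite{CG,CS}. For each prime $\ell$, including $p$, one has
\[
a_m(T_\ell f)=a_{m\ell}(f)+a_{m/\ell}(\langle\ell\rangle f)\,,
\]
where the last term is omitted if $\ell\mid M$ or $\ell\nmid m$.

\begin{theorem}
\label{th:JL}
Let $p$ be any prime not dividing $\fd N$.
\begin{enumerate}[\quad\rm(1)]
\item
The series $\Phi=\sum_{m\ge1}T_m\,q^m$ is a Katz form of weight one and level $\Gamma_1(M)$ with coefficients in $\TT^D$. The diamond operator $\langle d\rangle$ of $X_1(M)$ multiplies it by $\langle d\rangle\in\TT^D$, and $2\Phi$ is cuspidal.
\item
There is a surjective map of $W$-algebras
\[
\TT(M)\longrightarrow\TT^D\qquad\text{with $T_m\mapsto T_m$ and $\langle d\rangle\mapsto\langle d\rangle$.}
\]
\end{enumerate}
\end{theorem}

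\begin{proof}
(1) By Proposition~\ref{pr:hecke}, the components of $\Phi$ under \eqref{eq:End} are the series $\Phi(\varphi_{ij})$, and $\varphi_{ij}(0)=0$. Theorem~\ref{th:modularity} shows that $\Phi$ is a Katz form of weight one and level $\Gamma(M)$, and that $2\Phi$ is cuspidal. It has coefficients in $\TT^D$ by the $q$-expansion principle.

Let $\gamma=\left[\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right]$ be in $\Gamma_0(M)$. By \eqref{eq:gamma0}, the function $\varphi_{ij}|\gamma$ is the characteristic function of $D\cap g_i\tilde a\Delta g_j^{-1}$, so it vanishes at $0$. Replacing $\Delta$ by $\tilde a\Delta$ replaces $T_m$ by $\langle a\rangle^{-1}T_m=\langle d\rangle T_m$, over $\CC$ and hence on $C$. So Theorem~\ref{th:modularity}(2) gives $\Phi|\gamma=\langle d\rangle\Phi$. In particular $\Phi$ descends to $X_1(M)$.

(2) By (1) there is a $W$-linear map
\[
\Hom_W(\TT^D,E/W)\longrightarrow\hh^0(X_1(M),\omega\otimes E/W)\,,\qquad\chi\mapsto\sum_{m\ge1}\chi(T_m)q^m\,,
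\]
that commutes with the diamond operators. It commutes with each $T_\ell$, by \eqref{eq:euler} and the formula for $a_m(T_\ell f)$.

Consider a polynomial in these operators that is zero in $\TT(M)$, and let $t$ be its value in $\TT^D$. Applying it to the image of $\chi$ and taking the coefficient of $q$ gives $\chi(t)=0$. This holds for all $\chi$, so $t=0$.
\end{proof}

\begin{remark}
All the objects in Theorem~\ref{th:JL} are also defined over $\ZZ_p$, and their formation commutes with flat base change. The completion of $W$ is faithfully flat over both $W$ and $\ZZ_p$. So the theorem holds with $\ZZ_p$ in place of $W$, and we use these coefficients from now on.
\end{remark}

\begin{remark}
In case (a), for a prime $\ell\mid\fd$ the set $\Delta_{\ell^2}$ is the coset of the central element that is $\ell$ at $\ell$ and $1$ elsewhere. Thus $\ell\,T_\ell^2=\langle\ell\rangle$ in $\TT^D$, where the diamond operator is taken modulo $N$. So the surjection factors through the quotient of $\TT(M)$ in which the diamond operators depend only on $d$ modulo $N$ and these relations hold. These are the relations that generate the kernel in the situation of \cite[Theorem 14.10]{IKM1}.
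\end{remark}

Here is the statement for individual eigenforms.

\begin{corollary}
\label{co:eigenform}
Let $A$ be a $\ZZ_p$-algebra, and let $f\in\hh^i(Y,\omega\otimes A)$ be a Hecke eigenclass with zero annihilator in $A$, for $i=0$ or $1$. If $T_mf=a_mf$, then $\sum a_mq^m$ is a Katz eigenform of weight one and level $\Gamma_1(M)$ over $A$, with the same diamond character as $f$.
\end{corollary}

\begin{proof}
The algebra $\TT^D$ acts on $\hh^i(C\otimes^{\mathrm L}A)=\hh^i(Y,\omega\otimes A)$. So $f$ defines a ring homomorphism $\TT^D\to A$. Apply it to $\Phi$.
\end{proof}

Although Galois representations played no part in the proof, the theorem supplies them, with the expected behavior at $p$.

\begin{corollary}
\label{co:galois}
There is a continuous two-dimensional determinant of $G_\QQ$ with values in $\TT^D$ that is unramified at each prime $\ell\nmid\fd N$, including $\ell=p$. The characteristic polynomial of $\operatorname{Frob}_\ell$ is $X^2-T_\ell X+\langle\ell\rangle$.
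\end{corollary}

\begin{proof}
Calegari and Specter~\cite{CS} construct a determinant with these properties with values in $\TT(M)$. Compose it with the map in Theorem~\ref{th:JL}(2).
\end{proof}

\subsubsection*{Notes}
Over $\CC$, the theta correspondence between $D^\times\times D^\times$ and $\GL_2$ is due to Shimizu~\cite{Shimizu}. In higher weight $k$, the sum $\sum_x(x,w)^{-k}$, evaluated with one variable in the lower half plane, is Zagier's kernel for the Hecke operators~\cite{Zagier}. In weight one that sum diverges, and we keep only its polar part on $\fH\times\fH$. Integrality of theta lifts of characteristic zero forms has been studied by Prasanna~\cite{Prasanna}, for Shimizu's lift, and by Berger~\cite{Berger}, for Betti cohomology classes.

\begin{thebibliography}{99}

\bibitem{Berger}
T.~Berger, \emph{Arithmetic properties of similitude theta lifts from orthogonal to symplectic groups}, Manuscripta Math. \textbf{143} (2014).

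\bibitem{Bor98}
R.~E. Borcherds, \emph{Automorphic forms with singularities on Grassmannians}, Invent. Math. \textbf{132} (1998), 491--562.

\bibitem{Bor99}
R.~E. Borcherds, \emph{The Gross--Kohnen--Zagier theorem in higher dimensions}, Duke Math. J. \textbf{97} (1999), 219--233.

\bibitem{BBG}
J.~M. Borwein, P.~B. Borwein, and F.~G. Garvan, \emph{Some cubic modular identities of Ramanujan}, Trans. Amer. Math. Soc. \textbf{343} (1994), 35--47.

\bibitem{Buzzard}
K.~Buzzard, \emph{Integral models of certain Shimura curves}, Duke Math. J. \textbf{87} (1997), 591--612.

\bibitem{CG}
F.~Calegari and D.~Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. \textbf{211} (2018), 297--433.

\bibitem{CS}
F.~Calegari and J.~Specter, \emph{Pseudorepresentations of weight one are unramified}, Algebra Number Theory \textbf{13} (2019), 1583--1596.

\bibitem{Edixhoven}
B.~Edixhoven, \emph{Comparison of integral structures on spaces of modular forms of weight two, and computation of spaces of forms mod $2$ of weight one}, with appendices by J.-F. Mestre and G.~Wiese, J. Inst. Math. Jussieu \textbf{5} (2006), 1--34.

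\bibitem{Hormann}
F.~H\"ormann, \emph{The geometric and arithmetic volume of Shimura varieties of orthogonal type}, CRM Monograph Series, vol.~35, Amer. Math. Soc., 2014.

\bibitem{HM}
B.~Howard and K.~Madapusi Pera, \emph{Arithmetic of Borcherds products}, Ast\'erisque \textbf{421} (2020), 187--297.

\bibitem{IKM1}
S.~B. Iyengar, C.~B. Khare, and J.~Manning, \emph{Congruence modules and the Wiles--Lenstra--Diamond numerical criterion in higher codimensions}, Invent. Math. \textbf{238} (2024).

\bibitem{IKM2}
S.~B. Iyengar, C.~B. Khare, and J.~Manning, \emph{The commutative algebra of congruence ideals and applications to number theory}, arXiv preprint, October 2025.

\bibitem{Katz}
N.~M. Katz, \emph{$p$-adic properties of modular schemes and modular forms}, Modular functions of one variable III, Lecture Notes in Math., vol.~350, Springer, 1973, pp.~69--190.

\bibitem{KMP}
W.~Kim and K.~Madapusi Pera, \emph{$2$-adic integral canonical models}, Forum Math. Sigma \textbf{4} (2016), e28.

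\bibitem{Kisin}
M.~Kisin, \emph{Integral models for Shimura varieties of abelian type}, J. Amer. Math. Soc. \textbf{23} (2010), 967--1012.

\bibitem{MP16}
K.~Madapusi Pera, \emph{Integral canonical models for spin Shimura varieties}, Compos. Math. \textbf{152} (2016), 769--824.

\bibitem{MP19}
K.~Madapusi Pera, \emph{Toroidal compactifications of integral models of Shimura varieties of Hodge type}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{52} (2019), 393--514.

\bibitem{Nikulin}
V.~V. Nikulin, \emph{Integral symmetric bilinear forms and some of their applications}, Math. USSR Izv. \textbf{14} (1980), 103--167.

\bibitem{Prasanna}
K.~Prasanna, \emph{Integrality of a ratio of Petersson norms and level-lowering congruences}, Ann. of Math. (2) \textbf{163} (2006), 901--967.

\bibitem{Scheithauer}
N.~R. Scheithauer, \emph{The Weil representation of $\SL_2(\ZZ)$ and some applications}, Int. Math. Res. Not. (2009), no.~8, 1488--1545.

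\bibitem{Shimizu}
H.~Shimizu, \emph{Theta series and automorphic forms on $\GL_2$}, J. Math. Soc. Japan \textbf{24} (1972), 638--683.

\bibitem{WW}
H.~Wang and B.~Williams, \emph{Modular forms with poles on hyperplane arrangements}, arXiv:2112.06524.

\bibitem{YZZ}
X.~Yuan, S.-W. Zhang, and W.~Zhang, \emph{The Gross--Kohnen--Zagier theorem over totally real fields}, Compos. Math. \textbf{145} (2009), 1147--1162.

\bibitem{Zagier}
D.~Zagier, \emph{The Eichler--Selberg trace formula on $\SL_2(\ZZ)$}, appendix in S.~Lang, \emph{Introduction to modular forms}, Springer, 1976.

\end{thebibliography}

\end{document}
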